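\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}

\title{Garside Structures from Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that $G\times\Z$ is a weak Garside group for every torsion-free hyperbolic group $G$, and that $(G*F)\times\Z$ is a Garside group for some finitely generated free group $F$. The same holds for toral relatively hyperbolic groups. A central extension of a hyperbolic group by $\Z$ is weak Garside exactly when it is torsion-free. In each case the lattice is the completion of an order defined by an asymmetric word metric. We also show that the corresponding statement for Helly groups is false.
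\end{abstract}

\tableofcontents

\section{Introduction}
Let $B_n$ be the braid group, ordered by declaring $a\le b$ when $a^{-1}b$ is a positive braid. This order is a lattice, and every braid lies between two powers of the half twist. These facts underlie Garside's solution of the conjugacy problem \cite{Gar69}. Dehornoy and Paris turned them into the definition of a Garside group \cite{DP99}, and allowing a groupoid in place of a group gives the weak Garside groups \cite{Bes06,DDGKM15}.

A nontrivial weak Garside group has infinite center, so a non-elementary hyperbolic group is never one. Haettel and Huang found that this obstruction can disappear after taking a product with $\Z$. They showed that $G\times\Z$ is Garside for surface groups, for groups with certain small cancellation or systolic presentations, and for many Artin groups \cite{HH25}. Their work raises the problem of deciding which groups $G$ have this property. Their criterion is a local condition on a presentation, and a general hyperbolic group does not come with a presentation on which to check it. To our knowledge the problem was open for hyperbolic groups, even in the weak sense.

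There is a parallel story for Helly groups, the groups acting geometrically on a graph in which pairwise intersecting balls have a common vertex. Hyperbolic groups are Helly, by Lang's theorem on injective hulls \cite{Lan13,CCGHO25}, and so are weak Garside groups \cite{HO21}. One can therefore ask whether $G\times\Z$ is weak Garside for every torsion-free hyperbolic group, or even for every torsion-free Helly group. We answer the first question positively and the second negatively.

\subsection{Garside groups and lattices}
We use the order-theoretic form of the definitions.

\begin{definition}\label{garside}
A \textbf{Garside lattice} is a lattice $L$ with finite intervals, together with an automorphism $\varphi$ such that $x<\varphi x$ for all $x$, and any $x,y\in L$ satisfy $x\le\varphi^jy$ for some $j$. A group is \textbf{weak Garside} if it acts on a Garside lattice by automorphisms commuting with $\varphi$, freely and with finitely many orbits. It is \textbf{Garside} if there is such an action with one orbit.
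\end{definition}

To recover a Garside category, take orbits of elements as objects, orbits of pairs $x\le y$ as morphisms, and the pairs $x\le\varphi x$ as the Garside map $\Delta$. Conversely, the morphisms of a Garside groupoid with a given source form a Garside lattice under the prefix order. See \cite{HH24} for this dictionary. All our structures have finite type: there are finitely many objects and finitely many simple morphisms. Some authors also require an additive length function. We check at the end of Section \ref{flats} that one exists for all the direct products below.

\subsection{Hyperbolic groups}

\begin{theorem}\label{main}
Let $G$ be a torsion-free hyperbolic group. Then $G\times\Z$ is a weak Garside group. For some $k\ge0$ the group $(G*F_k)\times\Z$ is a Garside group, whose Garside element generates the factor $\Z$.
\end{theorem}

In particular, every torsion-free hyperbolic group is a retract of a Garside group. This includes the fundamental groups of all closed negatively curved manifolds. We do not know whether one can always take $k=0$.

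The extension by $\Z$ does not have to split.

\begin{theorem}\label{extension}
Let $E$ be a central extension of a hyperbolic group by $\Z=\langle z\rangle$. Then $E$ acts on a Garside lattice with finite stabilizers and finitely many orbits, and $z$ acts as $\varphi$. Consequently $E$ is weak Garside if and only if it is torsion-free.
\end{theorem}

Both theorems follow from Lemmas \ref{criterion}, \ref{one orbit} and \ref{hyperbolic case}. Theorem \ref{extension} applies, for example, to every oriented circle bundle over a closed negatively curved manifold.

\subsection{Groups with flats}
A group is toral relatively hyperbolic if it is finitely generated, torsion-free, and hyperbolic relative to finitely many free abelian subgroups of finite rank. Limit groups and hyperbolic link groups are examples.

\begin{theorem}\label{toral}
Both conclusions of Theorem \ref{main} hold for toral relatively hyperbolic groups.
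\end{theorem}

The additional arguments are Lemmas \ref{toral I} and \ref{toral II}. The analogous combination theorem for Helly groups is due to Osajda and Valiunas \cite{OV24}. The two theories differ once a flat has rotational symmetry.

\begin{theorem}[Lemma \ref{quarter turn}]\label{helly}
There is a torsion-free Helly group $G$ such that $G\times\Z^m$ is not weak Garside for any $m\ge0$.
\end{theorem}

\subsection{Heuristic description of the lattice}
Think of $(x,r)\in G\times\Z$ as a ball with center $x$ and radius $r$, where negative radii are allowed. Say that $(x,r)\le(y,s)$ when $d(x,y)\le s-r$. In a metric tree, with real radii, any two balls have a smallest ball above them, and this order is a lattice. In a hyperbolic group such a ball exists only up to bounded error.

We add the missing joins and meets formally, by taking the Dedekind--MacNeille completion \cite{Mac37}. Two things then need to be proved. Each new element must be close to an old one, and only finitely many new elements can be close to a given old one.

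The completion is a directed relative of the injective hull, close to the directed tight spans of Hirai and Koichi \cite{HK12}. Our two statements are counterparts of the cocompactness and properness proved by Lang \cite{Lan13}. We keep track of the order using the relative metrics of Reid \cite{Rei25}, who defined them on $\R$-bundles over dual spaces of oriented geodesic currents.

\subsection{Future directions}
\begin{itemize}
\item Is $G\times\Z$ itself Garside for every torsion-free hyperbolic group $G$?
\item What is the least number of orbits when $G$ is a closed hyperbolic $3$-manifold group, and how does it compare with the volume?
\item For which cocompactly cubulated groups $G$ is $G\times\Z$ weak Garside? Do symmetries of flats give the only obstruction?
\end{itemize}

\section{From a relative metric to a lattice}
In this section we give two conditions under which the completion of an ordered set is a Garside lattice with finitely many orbits. Then we show how to reduce the number of orbits to one by enlarging the group.

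Throughout, $E$ is a group with a central element $z$ of infinite order, and $P$ is a set on which $E$ acts freely with finitely many orbits. We fix $o\in P$, and call the orbits of $\langle z\rangle$ \textbf{fibers}.

\subsection{Relative metrics}
The following is an integral version of the definition in \cite{Rei25}, with the opposite sign convention.

\begin{definition}
A \textbf{relative metric} is an $E$-invariant function $\rho:P\times P\to\Z$ such that
\begin{enumerate}
\item $\rho(za,b)=\rho(a,b)+1=\rho(a,z^{-1}b)$,
\item $\rho(a,c)\le\rho(a,b)+\rho(b,c)$,
\item $\rho(a,b)+\rho(b,a)=0$ if and only if $a$ and $b$ lie in the same fiber.
\end{enumerate}
We write $a\le b$ when $\rho(a,b)\le0$.
\end{definition}

This is an invariant partial order, and $\rho(a,b)$ is the least $j$ with $a\le z^jb$. Put
\[\sigma(a,b)=\rho(a,b)+\rho(b,a),\qquad e(a,p,b)=\rho(a,p)+\rho(p,b)-\rho(a,b).\]
Both functions are nonnegative and depend only on the fibers of their arguments. The triangle inequality gives
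\begin{equation}\label{lipschitz}
|e(a,p,b)-e(a,p',b)|\le\sigma(p,p').
\end{equation}

Let $A,B\subset P$ be nonempty sets with $A\le B$, meaning that $a\le b$ for all $a\in A$ and $b\in B$. Define
\[f(p)=\max_{a\in A}\rho(a,p),\qquad g(p)=\max_{b\in B}\rho(p,b),\qquad F=f+g.\]
The maxima exist because $\rho(a,p)\le\rho(b,p)$ and $\rho(p,b)\le\rho(p,a)$ whenever $a\le b$. The function $F$ is constant on fibers, and $|F(p)-F(p')|\le\sigma(p,p')$.

\subsection{Cuts}
A \textbf{cut} is a pair $(A,B)$ of nonempty subsets of $P$ such that $A$ is the set of lower bounds of $B$, and $B$ is the set of upper bounds of $A$. Let $L$ be the set of cuts, ordered by inclusion of the sets $A$. We identify $p\in P$ with the cut $(\{a\le p\},\{b\ge p\})$. For a cut $x=(A,B)$ we then have $A=\{a\in P:a\le x\}$ and $B=\{b\in P:x\le b\}$.

Every nonempty subset of $L$ with an upper bound has a join, obtained by intersecting the sets $B$. The dual statement holds for meets. Every cut lies in $[z^{-K}o,z^Ko]$ for some $K$, so $L$ is a lattice on which $E$ acts.

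We will verify the following two conditions.
\begin{enumerate}
\item[(I)] There is a constant $K_0$ such that, for all nonempty $A\le B$, the function $F$ takes a value at most $K_0$.
\item[(II)] For every $K\geq 0$ there is a finite set $W\subset L$ with the following property. If $a,b\in P$ satisfy
\begin{equation}\label{pair}
a\le b,\qquad \rho(a,o)\le K,\qquad \rho(o,b)\le K,
\end{equation}
then $a\le z^jw\le b$ for some $w\in W$ and $j\in\Z$.
\end{enumerate}
We call such a $w$ a \textbf{witness} for $a\le b$. Note that $w\in P$ is a witness as soon as $\rho(a,w)+\rho(w,b)\le0$, since we can take $j=\rho(a,w)$.

\begin{lemma}\label{criterion}
If (I) and (II) hold, then $(L,z)$ is a Garside lattice on which $E$ acts with finite stabilizers and finitely many orbits. In this case $E$ is weak Garside if and only if it is torsion-free.
\end{lemma}
\begin{proof}
For a cut $x=(A,B)$ we have $z^{-1}A\subset A$, and the inclusion is strict because $A$ is bounded above. So $x<zx$. Any two cuts lie in a common interval $[z^{-K}o,z^Ko]$, so they satisfy $x\le z^{2K}y$.

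Next we show that $[z^{-K}o,z^Ko]$ is finite. Take $W$ from (II), and choose $J\geq 0$ so that $z^Ko\le z^Jw$ and $z^{-J}w\le z^{-K}o$ for all $w\in W$. In (II), an exponent $j>J$ can be replaced by $J$, and an exponent $j<-J$ by $-J$. So for $a\le z^Ko$, the set
\[U_a=\{b\in P: z^{-K}o\le b,\ a\le b\}\]
is determined by which of the finitely many cuts $z^jw$, with $w\in W$ and $|j|\le J$, lie above $a$. There are therefore only finitely many sets $U_a$. A cut $(A,B)$ in the interval has $B=\bigcap_{a\in A}U_a$, so there are only finitely many such cuts. It follows that all intervals of $L$ are finite.

Given a cut $x=(A,B)$, use (I) to find $p$ with $F(p)\le K_0$. After moving $p$ in its fiber we have $f(p)=0$ and $g(p)\le K_0$. This says that $z^{-K_0}p\le x\le p$. Since intervals are finite and $P$ has finitely many orbits, so does $L$.

The stabilizer of $x\in[z^{-K}o,z^Ko]$ moves $o$ within the finite interval $[z^{-2K}o,z^{2K}o]$. The action on $P$ is free, so this stabilizer is finite. If $E$ is torsion-free it therefore acts freely on $L$. Conversely, a finite group acting on a lattice fixes the join of an orbit, so weak Garside groups are torsion-free.
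\end{proof}

\subsection{From finitely many orbits to one}
We glue copies of $L$ in the pattern of a tree, so that each point belongs to one copy for each orbit. Picantin \cite{Pic22} studied such cyclic amalgams of Garside groups.

\begin{lemma}\label{one orbit}
Suppose $(L,z)$ is a Garside lattice on which $E$ acts freely with $k+1$ orbits. Then
\[\Gamma=E*_{\langle z\rangle}(\langle z\rangle\times F_k)\]
is a Garside group with Garside element $z$. If $E=G\times\langle z\rangle$, then $\Gamma=(G*F_k)\times\langle z\rangle$.
\end{lemma}
\begin{proof}
Let $x_0,\dots,x_k$ represent the orbits. Let $t_1,\dots,t_k$ be a basis of $F_k$, and put $t_0=1$. Embed $L$ in $\Gamma$ by $\gamma x_i\mapsto\gamma t_i$ for $\gamma\in E$. Call the left translates of the image \textbf{sheets}. They are indexed by $\Gamma/E$, and each carries a copy of the order on $L$.

The incidence graph of sheets and fibers in $\Gamma$ is a tree. Indeed, it is the Bass--Serre tree of the graph of groups with two vertex groups $E$ and $\langle z\rangle$, joined by $k+1$ edges with group $\langle z\rangle$. Order $\Gamma$ by the transitive closure of the orders on the sheets. This relation is left-invariant.

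We check that it is a lattice order by attaching sheets one at a time. At each step a lattice $L_1$ meets a new sheet $L_2$ in a single fiber $Z$, which is a chain. Elements $x\in L_1$ and $y\in L_2$ satisfy $x\le y$ exactly when $x\le c\le y$ for some $c\in Z$, and similarly in the other direction. This defines a partial order on $L_1\cup L_2$ which restricts to the given orders. For any $x$, let $x^+$ be the least element of $Z$ above $x$.

If $x,x'\in L_1$, then an upper bound for them in $L_2$ lies above $\max(x^+,x'^+)$. So their join in $L_1$ is still their join in the union, and the same holds for $L_2$. Now let $x\in L_1$ and $y\in L_2$, and assume by symmetry that $y^+\le x^+$. The element $x\vee y^+$ of $L_1$ is an upper bound for $x$ and $y$. An upper bound in $L_1$ lies above $x$ and $y^+$, and one in $L_2$ lies above $x^+\ge x\vee y^+$. So $x\vee y^+$ is the join. Meets are dual. Each stage is thus a sublattice of the next, and $\Gamma$ is a lattice.

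Following a chain of sheets shows that any $x,y\in\Gamma$ satisfy $x\le z^jy$ for some $j$. Let $\rho(x,y)$ be the least such $j$, and define $\sigma$ as before. Then $\sigma$ adds up along the path in the tree between two fibers, and each sheet on the path contributes at least $1$. Each fiber lies in $k+1$ sheets, and a $\sigma$-ball in a sheet contains finitely many fibers. So every $\sigma$-ball in $\Gamma$ contains finitely many fibers. The interval $[x,z^jx]$ lies in the ball of radius $j$ about $x$ and meets each fiber in a finite set. Hence all intervals are finite.
\end{proof}

\section{Hyperbolic groups}
We now let $G=E/\langle z\rangle$ be finitely generated, with word metric $d$. We fix an equivariant map $P\to G$, and use it to regard $d$ as a pseudometric on $P$. A $d$-ball contains finitely many fibers. In this section we isolate the part of the argument which uses thin triangles, and then apply it to central extensions.

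\subsection{Gates}
\begin{definition}
A \textbf{system of gates} assigns to each unordered pair $\{a,b\}$ in $P$ a subset of $P$, whose elements are called its gates, so that the following hold for some constant $C\ge1$.
\begin{enumerate}
\item[(G1)] $d\le\sigma\le C(d+1)$.
\item[(G2)] If $p$ is a gate of $\{a,b\}$, there is $w\in P$ with $d(p,w)\le C$ and $e(a,w,b)=0$.
\item[(G3)] For all $a,b,c\in P$, each gate of $\{a,b\}$ is within distance $C$ of a gate of $\{a,c\}$ or of $\{c,b\}$.
\end{enumerate}
\end{definition}

Put $C'=C(3C+1)$. By (G1), (G2) and \eqref{lipschitz},
\begin{equation}\label{near gate}
e(a,p,b)\le C'\quad\text{whenever $p$ is within $2C$ of a gate of $\{a,b\}$.}
\end{equation}
For integers $t\le T$, say that $a$ is \textbf{$(t,T)$-visible} from $p$ if either $d(p,a)\le T$, or $\{p,a\}$ has a gate $p'$ with $t\le d(p,p')\le T$.

\begin{lemma}\label{descent}
Let $A\le B$ be nonempty. Suppose that $p$ minimizes $F$, and that $a_0\in A$ satisfies $\rho(a_0,p)=f(p)$. If $a_0$ is $(t,T)$-visible from $p$ for some $t>2C'$, then
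\[F(p)\le3C(T+1)+C'.\]
\end{lemma}
\begin{proof}
If $d(p,a_0)\le T$, then $g(p)\le\rho(p,a_0)$ gives $F(p)\le\sigma(p,a_0)\le C(T+1)$. Otherwise let $p'$ be the gate, and put $s=\sigma(p,p')$. Then $t\le s\le C(T+1)$. Suppose for contradiction that $F(p)>3s+C'$.

Call $a\in A$ active if $\rho(a,p)\ge f(p)-s$, and call $b\in B$ active if $\rho(p,b)\ge g(p)-s$. For active $a$ and $b$ we have $e(a,p,b)\ge F(p)-2s$, because $\rho(a,b)\le0$. By \eqref{lipschitz}, $e(a,p',b)>C'$. So $p'$ is not within $2C$ of any gate of $\{a,b\}$.

Applying (G3) to $p,a_0,b$ now shows that $p'$ is within $C$ of a gate of $\{p,b\}$, for every active $b$. Applying it again to $p,b,a$ shows that $p'$ is within $2C$ of a gate of $\{p,a\}$, for every active $a$. By \eqref{near gate}, an active $a$ satisfies
\[\rho(a,p')\le\rho(a,p)-\rho(p',p)+C'.\]
An inactive $a$ satisfies
\[\rho(a,p')\le f(p)-s+\rho(p,p')=f(p)-\rho(p',p).\]
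Hence $f(p')\le f(p)-\rho(p',p)+C'$. In the same way $g(p')\le g(p)-\rho(p,p')+C'$. Adding these gives $F(p')\le F(p)-s+2C'<F(p)$, a contradiction.
\end{proof}

\begin{lemma}\label{witness}
Suppose that $a,b$ satisfy \eqref{pair}, and that $a$ is $(t,T)$-visible from $o$ for some $t\ge2K+2C'$. Then $a\le b$ has a witness $w\in P$ with $d(o,w)\le T+2C$.
\end{lemma}
\begin{proof}
If $d(o,a)\le T$, take $w=a$. Otherwise let $p$ be the gate of $\{o,a\}$. If $p$ is within $C$ of a gate of $\{a,b\}$, then (G2) gives a point $w$ within $2C$ of $p$ such that $\rho(a,w)+\rho(w,b)=\rho(a,b)\le0$.

If not, then $p$ is within $C$ of a gate of $\{o,b\}$. Both $e(a,p,o)$ and $e(o,p,b)$ are then at most $C'$, so
\[\rho(a,p)+\rho(p,b)\le\rho(a,o)+\rho(o,b)-\sigma(o,p)+2C'\le2K-t+2C'\le0.\]
In this case take $w=p$.
\end{proof}

\subsection{A relative metric on a central extension}
Suppose that $G$ is hyperbolic. Neumann and Reeves \cite{NR97} proved that every central extension of $G$ by $\Z$ is defined by a bounded cocycle. That is, there are a section $x\mapsto\hat x$ of $E\to G$ with $\hat1=1$, and an integer $D\ge0$, such that the function $q(\hat xz^m)=m$ satisfies
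\[|q(ab)-q(a)-q(b)|\le D\qquad\text{for all }a,b\in E.\]
For $E=G\times\Z$ we use the obvious section and $D=0$.

\begin{lemma}\label{hyperbolic case}
There is a relative metric on $P=E$ which satisfies (I) and (II).
\end{lemma}
\begin{proof}
Let $S$ be the finite symmetric generating set defining $d$, and put $M=D+1$. A path from $a$ to $b$ is a word $s_1\cdots s_k$ in $S$ such that
\[a\hat s_1\cdots\hat s_kz^m=b\]
for some $m\in\Z$. Its cost is $Mk-m$. Costs add under concatenation. Since $|q(a^{-1}b)-m|\le Dk$, we have
\begin{equation}\label{cost}
k\le\operatorname{cost}+q(a^{-1}b)\le(2D+1)k.
\end{equation}
In particular costs are bounded below, and we let $\rho(a,b)$ be the least cost of a path from $a$ to $b$.

Invariance and the first two axioms of a relative metric are immediate. The number $\sigma(a,b)$ is the least cost of a loop at $a$ passing through the image of $b$ in $G$. Applying \eqref{cost} to loops gives
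\[2d(a,b)\le\sigma(a,b)\le2(2D+1)d(a,b).\]
This proves the third axiom, and also (G1).

By \eqref{cost}, a path of least cost from $a$ to $b$ has length at most $(2D+1)d(a,b)$. Its subpaths also have least cost, so it is a $(2D+1,0)$-quasi-geodesic in the Cayley graph. Every $w$ lying over one of its vertices has $e(a,w,b)=0$.

Declare the gates of $\{a,b\}$ to be the points lying over vertices of geodesics between the images of $a$ and $b$. Then (G2) follows from stability of quasi-geodesics, and (G3) from slimness of triangles \cite[III.H.1]{BH99}.

With these gates, every point is $(t,t)$-visible from every other point, for every $t$. The integer valued function $F$ either takes a nonpositive value or has a minimum, so Lemma \ref{descent} gives (I). Lemma \ref{witness} gives (II), where $W$ consists of one point from each fiber in a ball about $o$.
\end{proof}

Together with Lemmas \ref{criterion} and \ref{one orbit}, this proves Theorems \ref{main} and \ref{extension}.

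\section{Abelian peripheral subgroups}\label{flats}
In this section $G$ is finitely generated and hyperbolic relative to nontrivial free abelian subgroups $H_1,\dots,H_r$ of finite rank, and $E=G\times\Z$. A geodesic can now travel for a long time near a peripheral coset without passing a gate. We choose the metric so that, over each peripheral coset, the order is the coordinatewise order on a subgroup of finite index in $\Z^{n+1}$. Coordinatewise maxima will take the place of gates there.

\subsection{A weighted graph}
Identify $H_i$ with $\{h\in\Z^{n+1}:\sum_jh_j=0\}$, where $n$ is its rank. Put
\[N(h)=\max_jh_j,\qquad S_i=\{h\in H_i:N(h)=1\}.\]
The set $S_i$ is finite, and $N(h)$ is the least number of elements of $S_i$ with sum $h$. Indeed, $N$ is subadditive, and the nonnegative vector $N(h)\one-h$ is a sum of $N(h)$ nonnegative integer vectors with coordinate sum $n+1$. Here $\one=(1,\dots,1)$. For $y,y'$ in the same coset of $H_i$, write $N(y,y')=N(y^{-1}y')$.

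Let $d$ be the word metric of a finite symmetric generating set $S$ containing every $S_i$. For a peripheral coset $Y$, let $\pi_Y:G\to Y$ be a closest point projection. We need the following standard facts.
\begin{enumerate}
\item[(R1)] The distance $d(\pi_Yx,\pi_Yx')$ is uniformly bounded when $d(x,x')\le1$, and also when $x,x'$ lie in a common peripheral coset other than $Y$.
\item[(R2)] Given quasi-geodesic constants, there is $R$ with the following property. If $d(\pi_Yx,\pi_Yx')\ge R$, then every quasi-geodesic edge path from $x$ to $x'$ passes within $R$ of both projections.
\item[(R3)] Each geodesic has a set of \emph{transition vertices}, with three properties. A transition vertex of one side of a triangle is uniformly close to a transition vertex of another side. A quasi-geodesic with the same endpoints as a geodesic passes close to each of its transition vertices, with a bound depending only on the quasi-geodesic constants. A subsegment containing no transition vertex lies in a uniform neighborhood of one peripheral coset.
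\end{enumerate}
See \cite{Sis13} for (R1) and (R2), and \cite[Section 8]{Hru10} and \cite{Sis12} for (R3).

Form a weighted directed graph with vertex set $V=G\times\{0,\dots,r\}$. It has \textbf{heavy} edges of cost $M$, in both directions, between $(x,0)$ and $(xs,0)$ for $s\in S$, and between $(x,0)$ and $(x,i)$ for $i\ge1$. It has \textbf{light} edges of cost $1$ from $(x,i)$ to $(xh,i)$ for $h\in S_i$.

A \textbf{flat} is a set $Y=xH_i\times\{i\}$. Using the map $V\to G$, we regard $\pi_Y$ as a retraction from $V$ to the flat $Y$. By (R1) there is an integer $C_0\ge1$, independent of $M$, which bounds $N(\pi_Yv,\pi_Yv')$ whenever $v,v'$ are joined by a heavy edge or lie in a common flat other than $Y$. We take $M=4C_0$.

Let $\ell(v,v')$ be the least cost of a directed path from $v$ to $v'$. Then $d\le\ell\le M(d+2)$. On $P=V\times\Z$ define the relative metric
\[\rho((v,m),(v',m'))=\ell(v,v')+m-m'.\]
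Paths of least cost project to uniform quasi-geodesics in $G$. So, by (R3), the points lying over transition vertices of geodesics form a system of gates. We enlarge its constant $C$ so that it also bounds the neighborhood in (R3).

From now on $O(1)$ denotes a quantity bounded in terms of this data alone. We apply $\pi_Y$ to a point of $P$ by applying it to its image in $V$.

\subsection{The metric near a flat}

\begin{lemma}\label{flat geometry}
There is a constant $\Lambda$ such that the following hold for every flat $Y$, with $\pi=\pi_Y$.
\begin{enumerate}
\item[(a)] On $Y$ we have $\ell=N$.
\item[(b)] If $d(\pi v,\pi v')\ge\Lambda$, then every path of least cost from $v$ to $v'$ meets $Y$.
\item[(c)] For $v\in V$ and $y\in Y$, both $e(v,\pi v,y)$ and $e(y,\pi v,v)$ are $O(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider a path from $v_1$ to $v_2$ which has $k$ heavy edges and uses no light edge of $Y$. Its light edges form at most $k+1$ runs, each inside one other flat. Therefore
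\begin{equation}\label{excursion}
N(\pi v_1,\pi v_2)\le(2k+1)C_0,\qquad\operatorname{cost}\ge4kC_0.
\end{equation}
An excursion which leaves $Y$ and returns has $k\ge1$. It thus costs at least as much as the best path inside $Y$ with the same endpoints. This proves (a).

For (b), assume $d(\pi v,\pi v')\ge R$, with $R$ as in (R2). A path of least cost has a subpath from some $v_1$ to some $v_2$, where one of these vertices is within $R$ of $\pi v$ and the other is within $R$ of $\pi v'$. By (a), the subpath costs at most $N(\pi v_1,\pi v_2)+O(1)$. If it misses $Y$, then \eqref{excursion} shows that it costs at least $2N(\pi v_1,\pi v_2)-2C_0$. So $N(\pi v_1,\pi v_2)=O(1)$, and hence $d(\pi v,\pi v')=O(1)$.

For (c), a path of least cost between $v$ and $y$, in either direction, passes within $R$ of $\pi v$. This is clear if $d(\pi v,y)<R$, and otherwise it is (R2). Now use \eqref{lipschitz}.
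\end{proof}

Choose a basepoint $y\in Y$. The map $(yh,m)\mapsto m\one-h$ identifies $Y\times\Z$ with the set of vectors in $\Z^{n+1}$ whose coordinate sum is divisible by $n+1$. By part (a), in these coordinates
\begin{equation}\label{coordinates}
\rho(u,v)=\max_j(u_j-v_j).
\end{equation}
In particular, the order on $Y\times\Z$ is the coordinatewise order.

\begin{lemma}\label{invisible}
If $a$ is not $(t,T)$-visible from $p$, there is a flat $Y$ with $d(p,Y)\le t+C$ and $d(p,\pi_Ya)\ge T-C$.
\end{lemma}
\begin{proof}
Take a geodesic in $G$ from the image of $p$ to the image of $a$. Its subsegment between distances $t$ and $T$ has no transition vertex, so it lies within $C$ of a flat $Y$. This gives the first inequality. It also gives $d(a,\pi_Ya)\le d(a,p)-T+C$, which implies the second.
\end{proof}

\subsection{The two conditions}

\begin{lemma}\label{toral I}
Condition (I) holds.
\end{lemma}
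\begin{proof}
Let $A\le B$ be nonempty. We may assume that $F$ is positive, so that it has a minimum at some point $p$. Choose $a_0\in A$ with $\rho(a_0,p)=f(p)$. Fix an integer $t>2C'$. We will choose $T$ below, and no implicit constant will depend on it.

If $a_0$ is $(t,T)$-visible from $p$, then Lemma \ref{descent} bounds $F(p)$. Otherwise take the flat $Y$ from Lemma \ref{invisible}, write $\pi=\pi_Y$, and choose $y\in Y\times\Z$ with $d(p,y)\le t+C$.

For $a\in A$, let $\tilde a$ be the point over $\pi a$ with $\rho(a,\tilde a)=0$. For $b\in B$, let $\tilde b$ be the point over $\pi b$ with $\rho(\tilde b,b)=0$. By Lemma \ref{flat geometry}(c), every $u\in Y\times\Z$ satisfies
\begin{equation}\label{projection}
\rho(a,u)=\rho(\tilde a,u)+O(1),\qquad\rho(u,b)=\rho(u,\tilde b)+O(1).
\end{equation}
In particular $\rho(\tilde a,\tilde b)\le F(y)+O(1)$, so we can choose $a_1\in A$ and $b_1\in B$ attaining
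\[\Theta=\max_{a\in A,\,b\in B}\rho(\tilde a,\tilde b).\]

Take the coordinatewise maximum of all the vectors $\tilde a$. Add $0$ or $1$ to each coordinate to obtain a point $c\in Y\times\Z$. By \eqref{coordinates}, $f(c)\le0$ and $g(c)\le\Theta+1$. Hence $F(p)\le\Theta+1$, and it suffices to bound $\Theta$.

If $d(\pi a,\pi b)\ge\Lambda$, then Lemma \ref{flat geometry}(b) gives $u\in Y\times\Z$ with $\rho(a,u)+\rho(u,b)=\rho(a,b)\le0$. By \eqref{projection},
\begin{equation}\label{far pair}
d(\pi a,\pi b)\ge\Lambda\quad\Longrightarrow\quad\rho(\tilde a,\tilde b)\le O(1).
\end{equation}
We may therefore assume that $d(\pi a_1,\pi b_1)<\Lambda$. Then
\[\rho(\tilde b_1,\tilde a_1)=\sigma(\tilde a_1,\tilde b_1)-\Theta=O(1)-\Theta.\]

Put $y_1=\tilde a_1$. Call an element of $A$ or $B$ near if its projection is within $2\Lambda$ of $y_1$, and far otherwise. For far $a$, apply the triangle inequality along $a,\tilde a,\tilde b_1,\tilde a_1,u$. For far $b$, apply it along $u,\tilde b_1,\tilde a_1,\tilde b,b$. With \eqref{projection} and \eqref{far pair}, this gives
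\begin{equation}\label{far}
\rho(a,u)\le\rho(a_1,u)-\Theta+O(1),\qquad\rho(u,b)\le\rho(u,b_1)-\Theta+O(1)
\end{equation}
for all $u\in Y\times\Z$.

Unless $\Theta\le O(1)$, the maxima defining $f(y_1)$ and $g(y_1)$ are thus attained by near elements. Applying Lemma \ref{flat geometry}(c) and \eqref{lipschitz} to those elements, we get
\[F(y)\ge F(y_1)+\sigma(y,y_1)-O(1).\]
On the other hand $F(y)\le F(p)+\sigma(p,y)\le F(y_1)+O(1)$, by minimality of $F(p)$. So $d(p,y_1)=O(1)$.

Since $d(p,\pi a_0)\ge T-C$, we can choose $T$ so large that $a_0$ must be far. The choice of $a_0$ gives
\[\rho(a_1,y)\le\rho(a_1,p)+\rho(p,y)\le\rho(a_0,p)+\rho(p,y)\le\rho(a_0,y)+\sigma(p,y).\]
Comparing with \eqref{far} for $a=a_0$ and $u=y$, we conclude that $\Theta\le O(1)$.
\end{proof}

\begin{lemma}\label{toral II}
Condition (II) holds.
\end{lemma}
\begin{proof}
Given $K$, fix an integer $t\ge2K+2C'$. Only finitely many flats come within $t+C$ of $o$. For each of them choose a basepoint $y\in Y\times\{0\}$ with $d(o,y)\le t+C$. There is a constant $K'$ such that \eqref{pair} implies $\rho(a,y)\le K'$ and $\rho(y,b)\le K'$ for all these basepoints. Let $T$ be large compared with $t$ and $K'$.

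Suppose that $a,b$ satisfy \eqref{pair}. If $a$ is $(t,T)$-visible from $o$, then Lemma \ref{witness} provides a witness in one of finitely many fibers. Otherwise, by Lemma \ref{invisible}, one of our flats $Y$ has $d(y,\pi a)\ge T-t-2C$, where $\pi=\pi_Y$. We claim that there are $u,v\in Y\times\Z$ with
\[\rho(a,u)=0=\rho(v,b),\qquad u\le v,\qquad d(u,\pi a)=O(1),\qquad d(v,\pi b)=O(1).\]

First suppose $d(\pi a,\pi b)\ge\Lambda$. A path of least cost from $a$ to $b$ then meets $Y$. Take $u$ and $v$ over its first and last vertices in $Y$, at the heights given by the first condition. Then $\rho(u,v)=\rho(a,b)\le0$. The part of the path strictly before $u$ has least cost and misses $Y$, so Lemma \ref{flat geometry}(b) gives $d(u,\pi a)\le\Lambda+C_0$. The same argument applies to $v$.

Now suppose $d(\pi a,\pi b)<\Lambda$. Take both $u$ and $v$ over $\pi a$, again at the heights given by the first condition. As they lie in one fiber, Lemma \ref{flat geometry}(c) and \eqref{lipschitz} give
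\[\rho(u,v)=\rho(a,u)+\rho(u,b)\le\rho(a,y)+\rho(y,b)-\sigma(y,u)+O(1).\]
The right side is at most $2K'-(T-t-2C)+O(1)$, which is negative by our choice of $T$. This proves the claim.

Using Lemma \ref{flat geometry}(c) and \eqref{lipschitz} once more, we find that $\rho(u,y)$ and $\rho(y,v)$ are at most an integer $K''=K'+O(1)$, which we take to be positive. In coordinates based at $y$, this says $u\le K''\one$ and $v\ge-K''\one$. The vector $w=\max(u,-K''\one)$ therefore lies in the box $[-K'',K'']^{n+1}$ and satisfies $u\le w\le v$ coordinatewise.

Let $\hat w\in L$ be the join of all points of $Y\times\Z$ lying coordinatewise below $w$. Then
\[a\le u\le\hat w\le v\le b.\]
There are finitely many choices of $Y$ and $w$, so finitely many witnesses suffice.
\end{proof}

Together with Lemmas \ref{criterion} and \ref{one orbit}, this proves Theorem \ref{toral}.

\begin{remark}
The structures in Theorems \ref{main} and \ref{toral} have additive length functions. Let $\chi:G\times\Z\to\Z$ be the projection. If $x<\gamma x$ in $L$, there is $K$ with $z^{-K}o\le\gamma^jo$ for all $j\ge0$. Hence $d(o,\gamma^jo)\le j\chi(\gamma)+K$. Since $\gamma$ has infinite order, this forces $\chi(\gamma)\ge1$.

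Choose $h_0:L\to\Z$ with $h_0(\gamma x)=h_0(x)+\chi(\gamma)$. The Hasse diagram of $L$ modulo $E$ is a finite directed graph with $k+1$ vertices. Weight each edge by $k+1$ times the increment of $h_0$, minus one. No simple cycle has negative weight. So we can add an invariant integer function to $(k+1)h_0$ to get a function $h$ which increases by at least $1$ along every edge. The required length of $x\le y$ is $h(y)-h(x)$. On the group $\Gamma$ of Lemma \ref{one orbit}, use the homomorphism which equals $(k+1)\chi$ on $E$ and sends $t_i$ to $h(x_i)-h(x_0)$.
\end{remark}

\section{A Helly group with no Garside product}
Let $G=\Z^2\rtimes\Z$, where the generator of $\Z$ acts by a rotation of order four. This group is torsion-free. It acts freely and cocompactly on $\Z^3$ with the $\ell^\infty$ metric, which is the metric of a Helly graph.

We show that a Garside structure on $G\times\Z^m$ would give an invariant simplicial cone at large scales. The argument is the order-theoretic analog of Hoda's argument for crystallographic Helly groups \cite{Hod23}.

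\begin{lemma}\label{quarter turn}
The group $E=G\times\Z^m$ is not weak Garside for any $m\ge0$.
\end{lemma}
\begin{proof}
Suppose that $E$ acts on $(L,\varphi)$ as in Definition \ref{garside}. Let $\rho(x,y)$ be the least $j$ with $x\le\varphi^jy$, and put $\delta(x,y)=\max(\rho(x,y),\rho(y,x))$. This is an invariant metric with finite balls. If $\delta(x,y)=j\ge2$, then $x'=(y\vee\varphi^{-1}x)\wedge\varphi x$ satisfies $\delta(x,x')\le1$ and $\delta(x',y)\le j-1$. So $\delta$ is the metric of a locally finite connected graph.

Let $H=\Z^2\times4\Z\times\Z^m$. It is a normal abelian subgroup of finite index in $E$, which we write additively. Fix $o\in L$. By the \v Svarc--Milnor lemma, $h\mapsto h\cdot o$ is a quasi-isometry from $H$ to $L$. The function $h\mapsto\rho(h\cdot o,o)$ is subadditive and Lipschitz. It follows that there is a sublinear function $\nu$ on $X=H\otimes\R$ such that
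\[\frac1j\,\rho(h_j\cdot o,h_j'\cdot o)\to\nu(v-v')\quad\text{whenever }h_j/j\to v\text{ and }h_j'/j\to v'.\]
The function $\nu$ does not depend on $o$, so it is invariant under conjugation by $E$. Because the orbit map is a quasi-isometry, $\max(\nu(v),\nu(-v))$ is a norm. Declaring $v\le v'$ when $\nu(v-v')\le0$ thus makes $X$ an ordered vector space with a closed positive cone.

We claim that this order is a lattice. Given $v,v'$, choose sequences $h_j,h_j'$ as above. Choose $g_j\in H$ so that $g_j\cdot o$ is at bounded distance from $(h_j\cdot o)\vee(h_j'\cdot o)$. Since $\delta(x\vee x',x)\le\delta(x,x')$, a subsequence of $g_j/j$ converges to some $u\in X$. In $L$ we have
\[\rho(x\vee x',y)=\max(\rho(x,y),\rho(x',y)).\]
In the limit this becomes $\nu(u-w)=\max(\nu(v-w),\nu(v'-w))$ for all $w\in X$. So $u$ is the join of $v$ and $v'$, which proves the claim.

By Yudin's theorem, a finite dimensional Archimedean vector lattice is isomorphic to $\R^n$ with the coordinatewise order \cite[Chapter II]{Sch74}. The positive cone of $X$ is therefore simplicial.

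The generator of $E/H$ acts on $X$ with order four and permutes the extreme rays of this cone. A linear map of finite order which preserves each of these rays is the identity, so the permutation contains a $4$-cycle. On the span of those four rays the generator has $-1$ as an eigenvalue. But its only eigenvalues on $X$ are $1$, $i$ and $-i$, a contradiction.
\end{proof}

\end{document}
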